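# Phase transitions can be dense in an open set of finite-range interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A phase diagram is expected to consist of open regions where the free energy is analytic, separated by surfaces where phases coexist. This picture is known to fail for long-range many-body interactions. We show that it also fails for finite-range ones. In every dimension $d\ge2$ there is a nearest-neighbor interaction, with finitely many spin values, that has a whole neighborhood in which first-order transitions are dense. There is also a nearest-neighbor model whose transition temperatures are dense in an interval. The construction is a self-simulating hierarchy in the manner of Gács. It hides the state of each level from the thermal noise below it, while passing one parameter upwards with growing sensitivity.

## 1 Introduction

The pressure of a lattice system is a convex function of the interaction, and its kinks are the first-order phase transitions. The geometric form of the Gibbs phase rule says that the kinks lie on a locally finite system of surfaces, with the pressure analytic in between. We consider a weak consequence of this rule.

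> In a space of short-range interactions, is the set of interactions with a first-order transition nowhere dense? Is the pressure at least analytic on some dense open set?

Both answers are negative for $d\ge2$. For $d=1$ the pressure of a finite-range interaction is analytic, by the Perron–Frobenius theorem.

### 1.1 Historical remarks

Convexity alone shows that interactions with a unique translation-invariant equilibrium state are generic [GM]. This does not say that they contain any open set. Ruelle gave a heuristic theory of the coexistence manifolds [Ru]. Pirogov and Sinai proved the regular picture at low temperature, assuming finitely many periodic ground states and a Peierls condition [PS].

Israel showed that coexistence is dense in a very large space of interactions [I1, I2]. Further irregularities of large spaces were found in [DvE, So]. For continuous potentials on the line, the pressure can be an almost arbitrary convex function of the inverse temperature [KQ]. These results depend on interactions of long range; see [vEFS, §2.6] for the role of the choice of space.

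Finite-range models can have infinitely many transitions [FS], and chaotic renormalization flows occur on hierarchical lattices [MBK, DEE]. I know of no earlier finite-range model on $\mathbb Z^d$ with transitions dense in an interval of parameters, let alone for all nearby interactions.

### 1.2 Hierarchical constructions

The main idea comes from Gács's reliable cellular automata [G]. Cells form colonies that simulate larger cells of the same kind. Isolated damage is removed by the simulation, so its probability is roughly squared from one level to the next. The induction works in a class of generalized media that also permits misaligned cells. Durand, Romashchenko and Shen transferred self-simulation and hole repair to tilings [DRS], and we use their constructions.

Reliable automata have been turned into Gibbs states before [G, MT], by taking space-time histories. The local weights are then normalized, so the pressure carries no information. We work directly with equilibrium weights.

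### 1.3 New features

**Hiding.** In equilibrium it is not enough to correct an isolated error. Its weight depends on the surrounding tiles, so it acts on the next level as an uncontrolled field, multiplied by the volume of a colony. We prevent this by secret sharing, adapting the multiplication gadget of [ISW]. Local indistinguishability plays a similar part in the stability of topological order [BHM].

**A channel left open.** Each tile has one public letter, so a field on letters passes from level to level. At every level the system chooses one of three phases. The choice rounds a signal to the nearest integer, and the remainder is doubled and passed on. The equilibrium phase thus spells out the digits of the external field, and it changes whenever one digit does.

**Competing phases.** Phases that fall behind are gradually turned into damage, in the spirit of [Z, GKK].

### 1.4 Overview of the paper

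Sections 2 and 3 state the results. Section 4 constructs the tile set, and Section 5 introduces media. Section 6 states the main lemma, the Amplifier Lemma. Section 7 derives the theorems from it, and Section 8 proves it. Section 9 lists open problems.

## 2 Interactions

Fix $d\ge2$. Distances are taken in the maximum norm. We write $\mathrm{ball}(z,\ell)$ for the closed ball and $S^\ell$ for the set of points within distance $\ell$ of $S$. The torus is $\mathbb T=(\mathbb Z/N\mathbb Z)^d$, with $N$ large compared with the other lengths in use. The letter $C$ denotes constants depending only on $d$.

**Definition 2.1 (Interaction, pressure).** Given a finite spin set, an *interaction* is a translation-invariant family $\Phi=(\Phi_X)$ of real functions of the spins in $X$. Here $X$ ranges over the finite connected subsets of $\mathbb Z^d$. Let
$$\|\Phi\|_\delta=\sup_X\delta^{-|X|}\|\Phi_X\|_\infty .$$
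For small $\delta$, the interactions of finite norm form a Banach space $\mathcal B_\delta$. Every finite-range Hamiltonian is represented in it. The *pressure* is
$$p(\Phi)=\lim_N N^{-d}\log\sum_x\exp\Big(-\sum_X\Phi_X(x)\Big),$$
where $x$ runs over spin configurations on $\mathbb T$ and terms of diameter $\ge N/2$ are omitted.

The pressure is convex. If $t\mapsto p(\Phi+t\Lambda)$ is not differentiable at $0$, then $\Phi$ has two translation-invariant Gibbs states with different mean $\Lambda$-energy [I2]. We then say that $\Phi$ has a *first-order transition*.

## 3 Results

**Theorem 3.1 (Dense transitions).** There are a finite spin set and a one-site interaction $\Lambda$ with the following property. For every sufficiently small $\delta$ there is a nearest-neighbor interaction $\Phi^0$ such that, for every $\Psi$ with $\|\Psi\|_\delta\le1$, the function
$$t\mapsto p(\Phi^0+\Psi+t\Lambda)$$
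fails to be differentiable on a dense subset of $[-1,1]$.

**Corollary 3.2.** First-order transitions are dense in the open subset $\{\Phi^0+\Psi+t\Lambda:\|\Psi\|_\delta<1,\ |t|<1\}$ of $\mathcal B_\delta$, and the pressure is analytic at no point of it. The same holds in its intersection with the finite-dimensional space of interactions of range $R$, for every $R\ge1$.

**Theorem 3.3 (Dense transition temperatures).** There is a nearest-neighbor interaction $\Phi$, with finitely many spin values, such that $\beta\mapsto p(\beta\Phi)$ fails to be differentiable on a dense subset of $[1/2,1]$.

The spin set is very large. Generic uniqueness of course remains true in the set of Corollary 3.2. What fails is that the interactions with a unique phase have any interior there.

## 4 Codes

### 4.1 Tiles and colonies

A *tile set* is a finite set of unit cubes with colored faces. Each tile also bears a *letter*, which is $0$, $1$ or $2$. A pattern is *valid* if adjacent tiles agree on their common face.

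In the *labeled* tile set $\tau\times U$, a label from $U$ is added to all the colors of a tile. In the *seeded* tile set $\sigma\otimes\Omega$, each tile gets a seed from $\Omega$ that does not affect its colors.

A tile set has *addresses mod $Q$* if each tile has an address in $\{1,\dots,Q\}^d$, and the colors force it to increase by $e_j$ mod $Q$ in direction $j$. A *colony* is a valid pattern on a cube of side $Q$ whose lowest corner has address $(1,\dots,1)$.

Put $n=1000d$.

### 4.2 Secret sharing

Let $\sigma$ be a tile set whose tiles are determined by their colors, which are bit strings of a common length. Suppose a NAND circuit decides whether $2d$ colors and a letter form a tile. List the colors, the two bits of the letter and all gate values as a vector $v$ over $\mathbb F_2$.

Each gate is a quadratic equation, and $v_i^2=v_i$. So there are a bilinear map $q$ and vectors $c_0,c_1,c_2$ such that $q(v,v)=c_a$ holds exactly when $v$ is the vector of a tile with letter $a$.

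**Definition 4.1 (Shared tile set).** The tile set $\pi(\sigma)$ has addresses mod $n$. A tile with address $(i_1,\dots,i_d)$ holds vectors $y_1,\dots,y_d$ from the space of $v$. On each face it holds a *flow* value from the target space of $q$. Its letter is $0$ unless its address is $(1,\dots,1)$. The rules are:

1. If $i_j=i_{j'}$, then $y_j=y_{j'}$.
2. The flow vanishes on the boundary of a colony.
3. The flows on the faces of a tile sum to its *source*. The source is $q(y_1,y_2)$ if $i_3=\dots=i_d=1$, and $0$ otherwise. At address $(1,\dots,1)$ we add $c_a$, where $a$ is the letter of that tile.
4. Besides addresses, a face orthogonal to $e_j$ inside a colony shows the flow and all $y_{j'}$ with $j'\ne j$. On the boundary of a colony it shows the part of $y_{j+1}$ (index mod $d$) that corresponds to the color of that face.

**Lemma 4.2 (Sharing).** There is a finite set $\Omega$ with the following properties.

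(a) Each colony of $\pi(\sigma)$ determines a tile of $\sigma\otimes\Omega$, whose letter is the one at address $(1,\dots,1)$. Matching colonies determine matching tiles.

(b) In a valid pattern of colonies, each colony is determined by its tile and seed and by the seeds of its $d$ upper neighbors. By this rule every valid pattern of $\sigma\otimes\Omega$ produces a valid pattern of colonies, on the sites whose upper neighbors are present. Part (a) reads the pattern back.

(c) Fix a valid $\sigma$-pattern and choose independent uniform seeds. Consider a cube of side $201$ inside a $2\times\dots\times2$ array of the resulting colonies. The law of the $\pi(\sigma)$-pattern on this cube depends only on its position and on the letters of the $2^d$ tiles of $\sigma$.

*Proof.* By rules 1 and 4, a colony holds *shares* $v_1,\dots,v_n$ with $y_j=v_{i_j}$ everywhere. Put $v=\sum v_i$. The sources sum to $q(v,v)+c_a$, so a flow exists if and only if $v$ is the vector of a tile with letter $a$. The flow is then free off a fixed spanning tree and determined on it. Two colonies match if and only if all $n$ shares of their common color agree.

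Let the seed consist of the flow off the tree and of $v_1,\dots,v_{n-1}$, with the parts for the $d$ upper faces left out. This gives (a) and (b).

Uniform seeds produce the uniform law on the valid patterns of the array that lie over the given tiles. Let $v,v'$ be the vectors of two valid arrays of $\sigma$-tiles with the same letters. Since $n>201d$, some index $i_0$ is not a coordinate of any address in the cube.

In each colony add $v+v'$ to the share $v_{i_0}$. Neighboring colonies still match. The sources change only at addresses that have a coordinate equal to $i_0$, and their sum does not change. These addresses form a connected set, so the flow can be corrected, in a unique way, on a fixed spanning tree of that set. This is a bijection between the patterns over the two arrays, and it leaves the cube unchanged. ∎

### 4.3 Self-simulation

For a tile set $\pi$, let $\mathrm{thick}(\pi)$ be the set of valid $\pi$-patterns on $\{-50,\dots,50\}^d$. The color of a face is the part of the pattern shared with the neighbor on that side. The letter and the address are those of the central tile. This is the device of [DRS] for repairing holes.

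For a *digit* $b\in\{-1,0,1\}$ and a letter $a$, put
$$m_1(b,a)=6-4b^2+\mathbf 1_{a=1}-2b\,\mathbf 1_{a=2},\qquad m_2(b,a)=8+8b+2\cdot\mathbf 1_{a=2}.\tag{4.1}$$
These numbers are nonnegative and their sum is below $20$.

**Lemma 4.3 (Self-simulation).** There are $Q\ge200$ and a tile set $\sigma$ with addresses mod $Q$ such that $\tau=\mathrm{thick}(\pi(\sigma))$ satisfies the following.

(a) The colonies of $\sigma$ correspond bijectively to the tiles of $\tau\times\{-1,0,1\}$. Two colonies match exactly when their tiles do.

(b) The colony of a tile with digit $b$ and letter $a$ has $m_1(b,a)$ letters $1$ and $m_2(b,a)$ letters $2$. Their positions depend only on $(b,a)$ and are within distance $20$ of the center.

(c) There are valid $\tau$-patterns on arbitrarily large cubes.

*Proof.* This is the fixed-point construction of [DRS, §2]. For a one-tape Turing machine $\mathcal M$ and an integer $g$, put $Q=2^g$ and $k_0=2^{\lfloor\sqrt g\rfloor}$. Define $\sigma(\mathcal M,g)$ as follows.

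- A tile carries an address mod $Q$, a digit $b$ that must agree across all faces, and a value $a$ that must agree within the colony. Its letter is computed from these as (b) requires.
- Each face of a colony carries $k_0$ bits. For $i=(j-1)k_0+j'$, the $j'$-th bits of the two faces orthogonal to $e_j$ enter on the line whose other coordinates all equal $i$. They run to $(i,\dots,i)$, and then to $(i,1,\dots,1)$, lowering one coordinate at a time. Every point of this wire has a coordinate equal to $i$, so a tile carries at most $d$ wires.
- The plane $i_3=\dots=i_d=1$ holds the space-time diagram of $\mathcal M$. Its first row contains the bits from the wires, followed by $a$, $g$ and the text of $\mathcal M$. Its last row must show acceptance.

Unused fields are zero. Hence the colonies correspond bijectively to pairs of a digit and an accepted input.

The tiles of $\sigma(\mathcal M,g)$ are determined by their colors. They can be recognized in time polynomial in $g$ and the length of $\mathcal M$, and a circuit for this can be built in polynomial time. So the tiles of $\tau(\mathcal M,g)=\mathrm{thick}(\pi(\sigma(\mathcal M,g)))$ have colors of polynomial length and are recognizable in polynomial time. They too are determined by their colors.

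Let $\mathcal M_0$ be the machine that reads colors, $a$, $g$ and the text of any machine $\mathcal M$. It accepts if the colors, padded to $k_0$ bits, are those of a tile of $\tau(\mathcal M,g)$ with letter $a$. Its running time is polynomial in $k_0$, $g$ and the length of $\mathcal M$. Take $\mathcal M=\mathcal M_0$. For large $g$ the colors fit into $k_0$ bits and the computation fits into the colony. This proves (a) and (b).

Since $\sigma$ has a tile, $\pi(\sigma)$ has a colony, so $\tau$ is nonempty. A valid $\tau$-pattern of side $i\ge1$ can be encoded into one of side $(iQ-1)n-100>i$. This proves (c). ∎

From now on $\sigma$, $\tau$, $Q$ and $\Omega$ are fixed.

## 5 Media

### 5.1 Configurations and marks

As in [G], cells are not required to lie on a common grid.

**Definition 5.1 (Configuration).** A *configuration* of cell size $B$ places tiles at some points of $\mathbb T$, called *anchors*. The *bodies* $z+[0,B)^d$ of different anchors must be disjoint. The configuration is *regular at $z$* if its anchors in $\mathrm{ball}(z,2B)$ are exactly the points of one coset of $B\mathbb Z^d$ there, and neighbors among them match. Otherwise $z$ is a *defect*. The set of defects of $x$ is $\mathrm{Def}(x)$.

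On a connected regular set, the coset and the label are constant. A cube of side $B$ contains at most one anchor.

**Definition 5.2 (Local system).** Let $F=(F_S)_{S\subset\mathbb T}$ be a family of complex functions of the configuration. The points of $S$ are called *marks*. We say that $F$ has *range* $\ell\ge2B$ and *activity* $\varepsilon$ if
$$F_S(x)=\mathbf 1[\mathrm{Def}(x)\subset S^\ell]\prod_T w(T,x).\tag{5.1}$$
Here $T$ runs over the components of $S$, two marks being linked when their distance is at most $4\ell$. The *local weight* $w(T,x)$ is translation-invariant, depends only on $x$ in $T^{2\ell}$, and satisfies $|w(T,x)|\le\varepsilon^{|T|}$.

We write $w(S,x)$ for the product in (5.1), and $\Sigma F=\sum_SF_S$. Three remarks will be used without further mention.

- The range can be increased to any $\ell'>\ell$. The new local weight is $\mathbf 1[\mathrm{Def}(x)\cap T^{\ell'}\subset T^\ell]\,w(T,x)$.
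- The value $w(T,x)$ matters only when $x$ is regular on $T^{3\ell}\setminus T^\ell$.
- Systems are defined for all large $N$ at once, and the local weight of a fixed finite set does not depend on $N$. The constructions below are local, so they preserve this.

### 5.2 Operations on local systems

**Lemma 5.3 (Transport).** Let $\mathrm{Dec}$ and $\mathrm{Enc}$ be translation-invariant maps, in opposite directions, between two kinds of configurations with cell sizes at most $\ell/2$. Let their values at $z$ depend only on $\mathrm{ball}(z,\ell)$. Assume:

(a) If $x$ is regular on $\mathrm{ball}(z,\ell)$, then $\mathrm{Dec}\,x$ is regular at $z$ and $(\mathrm{Enc}\,\mathrm{Dec}\,x)(z)=x(z)$.

(b) The same holds with the two maps exchanged.

Let $F$ have range $\ell$ and activity $\varepsilon$. Then $F'_S(y)=\sum_{\mathrm{Dec}\,x=y}F_S(x)$ has range $3\ell$ and activity $K\varepsilon$, where $K$ is the number of patterns that $x$ can show on a ball of radius $2\ell$.

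*Proof.* By (a), a nonzero term has $\mathrm{Def}(y)\subset S^{2\ell}$ and $x=\mathrm{Enc}\,y$ outside $S^{2\ell}$. Conversely, suppose these two conditions hold. By (b), at every point outside $S^{3\ell}$ the configuration $x$ is regular and $\mathrm{Dec}\,x=y$. The remaining conditions split over the components of $S$ at range $3\ell$. Thus (5.1) holds with
$$w'(T,y)=\mathbf 1[\mathrm{Def}(y)\cap T^{3\ell}\subset T^{2\ell}]\sum_x w(T,x).\tag{5.2}$$
The sum is over configurations $x$ that equal $\mathrm{Enc}\,y$ outside $T^{2\ell}$, are regular on $T^{3\ell}\setminus T^\ell$, and satisfy $\mathrm{Dec}\,x=y$ on $T^{3\ell}$. It depends on $y$ in $T^{5\ell}$ only, and has at most $K^{|T|}$ terms. ∎

The next lemma is where the activity gets squared.

**Lemma 5.4 (Pairing).** Let $F$ have range $\ell$ and activity $\varepsilon\le1/(4A)$, where $A=(8\ell+1)^d$. Suppose that $\alpha(z,x)=w(\{z\},x)$ vanishes unless $x$ is regular on $\mathrm{ball}(z,\ell)$. Then
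$$\Sigma F(x)=\prod_{z\in\mathbb T}(1+\alpha(z,x))\cdot\Sigma F'(x),$$
where $F'$ has range $5\ell$ and activity $16eA^2\varepsilon^2$.

*Proof.*

1. *Cancel the isolated marks.* Put $c=-\alpha/(1+\alpha)$ and
$$\tilde F_S(x)=\sum_{S_0\cup S_1=S}F_{S_0}(x)\prod_{z\in S_1}c(z,x).$$
Then $\Sigma\tilde F=\Sigma F\cdot\prod_z(1+\alpha)^{-1}$. The family $\tilde F$ has range $\ell$, with local weights
$$\tilde w(T,x)=\sum_{T_0\cup T_1=T}\mathbf 1[\mathrm{Def}(x)\cap T^\ell\subset T_0^\ell]\,w(T_0,x)\prod_{z\in T_1}c(z,x).$$
Its activity is $4\varepsilon$, and $\tilde w(\{z\},x)=\alpha+c+\alpha c=0$.

2. *Drop half of the marks.* Let $S$ have no one-point component. Consider the subsets $S'\subset S$ that satisfy $S\subset S'^{\,4\ell}$ and contain at most half of each component. Such subsets exist: two-color a spanning tree of each component and keep the smaller class. Let $P(S'|S)$ be the uniform distribution on them. It factorizes over the components of $S$.

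Put $F'_{S'}=\sum_SP(S'|S)\tilde F_S$, so that $\Sigma F'=\Sigma\tilde F$. This family has range $5\ell$, with local weights
$$w'(T',x)=\sum_{T\subset T'^{\,4\ell}}P(T'|T)\,\mathbf 1[\mathrm{Def}(x)\cap T'^{\,5\ell}\subset T^\ell]\,\tilde w(T,x).$$
Only sets with $|T|\ge2|T'|$ contribute. Therefore
$$|w'(T',x)|\le(4A\varepsilon)^{2|T'|}\sum_{T\subset T'^{\,4\ell}}A^{-|T|}\le(16eA^2\varepsilon^2)^{|T'|}.\qquad∎$$

**Lemma 5.5 (Absorption).** Let $\varphi(z,x)$ be translation-invariant and depend only on $x$ in $\mathrm{ball}(z,\ell)$. Let it vanish when $x$ is regular on that ball. Suppose that $(\mathrm{Re}\,\varphi)^+$ sums to at most $\kappa$ over each ball of radius $2\ell$. If $F$ has range $\ell$ and activity $\varepsilon$, then $e^{\sum_z\varphi(z,x)}F$ has range $2\ell$ and activity $e^\kappa\varepsilon$.

*Proof.* Increase the range to $2\ell$, and multiply $w(T,x)$ by $\exp\sum_{z\in T^{2\ell}}\varphi(z,x)$. ∎

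## 6 The amplifier

Put $L=nQ$, $V=L^d$ and $\omega=Q^d\log|\Omega|$. For a small constant $\varepsilon_0$, let
$$B_k=L^k,\qquad\varepsilon_k=\varepsilon_0^{(5/4)^k},\qquad\theta_k=n^{-d}\log(1/\varepsilon_k),\qquad\kappa_k=4(k+1).$$
We take $\varepsilon_0$ so small that $\theta_k\ge100(k+1)$ for all $k$ and $\sum_k\varepsilon_k^{1/4}\le10^{-4}$. Decreasing it further, we may absorb any factor $e^{C(k+1)}$ into $\varepsilon_k^{-1/4}$.

**Definition 6.1 (Medium).** A *medium of level $k$* consists of:

- a set of labels $U\subset\{-1,0,1\}^k$;
- a complex *field* $h(u,a)$ on labels and letters;
- a local system $F$ of range $25B_k$ and activity $\varepsilon_k$, on configurations of $\tau\times U$ with cell size $B_k$.

The weight of a configuration is $W(x)=e^{h(x)}\Sigma F(x)$, where $h(x)$ is the sum of the fields of its cells. We split the field into a *vacuum value*, a *reference* and a *signal*:
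$$v(u)=h(u,0),\qquad r(u)=h(u,1)-h(u,0),\qquad s(u)=h(u,2)-h(u,0).$$

A valid pattern with label $ub$ is *encoded* into one with label $u$ in three stages. Replace its tiles by colonies of $\sigma$ with digit $b$, apply Lemma 4.2(b) with arbitrary seeds, and thicken. Each tile becomes $V$ tiles, with $e^\omega$ choices of seeds.

**Lemma 6.2 (Amplifier).** Let a medium of level $k$ be given. Split $U$ into a nonempty set $U^{\mathrm s}$ of *surviving* labels and a set of *doomed* labels, and choose a real number $G$. Assume
$$\begin{gathered}\mathrm{Re}\,h\le\kappa_k\ \text{ on }U,\qquad\mathrm{Re}\,h\ge-8\theta_k\ \text{ on }U^{\mathrm s},\\ \mathrm{Re}\,h\le-\theta_k\ \text{ on }U\setminus U^{\mathrm s},\qquad|G|\le\omega+3V\kappa_k.\end{gathered}\tag{6.1}$$
Then there are a local decoding map $x\mapsto x^*$, depending only on $k$ and $U^{\mathrm s}$, and a medium of level $k+1$ with labels $U^{\mathrm s}\times\{-1,0,1\}$, such that:

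(a) $\sum_{x^*=y}W(x)=e^{GN^d/V^{k+1}}W^*(y)$. The decoding inverts the encoding of valid patterns with surviving labels.

(b) There are errors with $|\mathrm{err}(ub,a)|\le\varepsilon_k^{1/2}$, independent of $G$ and $N$, such that
$$h^*(ub,a)=Vv(u)+m_1(b,a)\,r(u)+m_2(b,a)\,s(u)+\omega-G+\mathrm{err}(ub,a).$$

(c) The errors and the new local weights are real for real data. They depend holomorphically on any parameter on which the data depend holomorphically.

(d) If the local weights of all fixed nonempty finite sets vanish, the same holds in the new medium, and $\mathrm{err}=0$.

By (4.1), part (b) reads, up to the errors,
$$\begin{gathered}v^*(ub)=Vv+(6-4b^2)\,r+(8+8b)\,s+\omega-G,\\ r^*(ub)=r,\qquad s^*(ub)=2(s-br).\end{gathered}\tag{6.2}$$
The best digit is the one that brings $br$ closest to $s$. The new signal is twice the remainder.

## 7 Dense transitions: proof from the amplifier

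Take the tiles of $\tau$ as spins. Let $\mathrm{mis}(x)$ count the mismatched bonds of $x$, and let $\#_a(x)$ count its letters $a$. Define
$$Z_N(t)=\sum_{x\in\tau^{\mathbb T}}\exp\Big(-J(t)\,\mathrm{mis}(x)+r_0\#_1(x)+t\#_2(x)-\sum_X\Psi_X(x)\Big),$$
and let $p(t)$ be the corresponding pressure.

**Proposition 7.1.** Let $\delta$ be sufficiently small, $\|\Psi\|_\delta\le1$ and $|r_0-1|\le0.005$. Let $I\subset[-1,1]$ be an interval. Let $J$ be a real affine function with $\mathrm{Re}\,J(t)\ge2\log(1/\delta)$ for all complex $t$ within $1/10$ of $I$. Then $p$ fails to be differentiable on a dense subset of $I$.

*Proof of Theorems 3.1 and 3.3.* For Theorem 3.1, take $r_0=1$ and $J$ constant. For Theorem 3.3, take $19$ copies of each tile with letter $1$ and $7$ copies of every other tile. Use the Hamiltonian $J_1\,\mathrm{mis}-\#_2$ with $J_1$ large. At inverse temperature $t$, its partition function is $7^{N^d}Z_N(t)$ with $J(t)=tJ_1$, $\Psi=0$ and $r_0=\log(19/7)=0.998\ldots$ ∎

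### 7.1 The lowest level

We include an auxiliary complex parameter $\lambda$ with $|\lambda|<2$. Give a mismatched bond the weight $\lambda e^{-J(t)}$, and replace $e^{-\Psi_X}$ by $1+\lambda(e^{-\Psi_X}-1)$. The original model is the case $\lambda=1$.

Expand the product over $X$. Mark the ends of all mismatched bonds and all points of the chosen sets $X$. Give weight zero to configurations with a vacant site. Vacant sites and ends of mismatched bonds are defects, so the result has the form (5.1) with range $25$.

A bond contributes a factor of modulus at most $2\delta^2$, and a set $X$ at most $4\delta^{|X|}$. Extracting $\delta^{1/2}$ for each covered point gives
$$|w(T,x)|\le\delta^{|T|/2}\exp\Big(|T|\Big(4d\delta+4\sum_{X\ni0}\delta^{|X|/2}\Big)\Big)\le(e\sqrt\delta)^{|T|}.$$
For $e\sqrt\delta\le\varepsilon_0$ this is a medium of level $0$. Its only label is the empty word, and $(v,r,s)=(0,r_0,t)$. Except in Lemma 7.4 we take $\lambda=1$.

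### 7.2 Runs

Let $t$ be real and within $1/10$ of $I$. Apply the Amplifier Lemma repeatedly, with choices $(U_k^{\mathrm s},G_k)$. Put
$$\bar v_k=\max_uv_k(u),\qquad D_k(u)=\bar v_k-v_k(u),$$
$$f_k=\sum_{i<k}G_iV^{-i-1},\qquad p_k(u)=f_k+v_k(u)V^{-k}.$$
The *deficit* $D_k(u)$ measures how far the label $u$ has fallen behind. The number $p_k(u)$ is its estimate of the pressure.

**Definition 7.2 (Run).** A sequence of choices is a *run of tolerance* $c\in\{0,1,2\}$ if, at every level:

- $|\bar v_k|\le c(k+1)$;
- labels with $D_k\le4\theta_k-2c(k+1)$ survive;
- labels with $D_k>4\theta_k+2c(k+1)$ are doomed.

**Lemma 7.3 (Bounded signal).** Along a run, every label satisfies
$$|r-1|\le0.01,\qquad|s|\le1.2+D/2.\tag{7.1}$$
The hypotheses (6.1) hold, even if $h$ is changed by at most $(k+1)/2$. Every initial segment of a run can be continued, and
$$\big|\max_up_{k+1}(u)-\max_up_k(u)\big|\le CV^{-k}.\tag{7.2}$$

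*Proof.* The bound on $r$ follows from (6.2), since the errors are summable. The bound on $s$ holds at level $0$. Assume it at level $k$. Then
$$\bar v_k-1.2-\tfrac32D\le h\le\bar v_k+1.2-\tfrac12D,$$
which gives the conditions on $h$ in (6.1), with the stated room.

Put $\gamma_b=(6-4b^2)r+(8+8b)s$. Then $|\gamma_b|\le7+16|s|\le26.2+8D$. A label with $D=0$ survives, so
$$|\bar v_{k+1}+G_k-V\bar v_k-\omega|\le27.$$
This gives (7.2) and the bound on $G_k$. To continue a run, keep the labels with $D_k\le4\theta_k$ and choose $G_k$ to make $\bar v_{k+1}=0$.

It remains to prove the bound on $s$ for a new label $ub$, with signal $s^*$ and deficit $D^*$.

*Case $|s|\le1.4$.* Some digit $b'$ has $|s-b'r|\le r/2$. Put $y=|s-br|$. Comparing $ub$ with $ub'$,
$$D^*\ge\tfrac4r\big(y^2-(s-b'r)^2\big)-0.001\ge3.96y^2-1.02 .$$
Hence $1.2+D^*/2\ge0.69+1.98y^2\ge2y+0.001\ge|s^*|$.

*Case $|s|>1.4$.* Now $D\ge2|s|/7$. Comparing with a label of deficit zero, and using $V\ge1000$,
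$$D^*\ge VD-16|s|-35\ge8|s|\ge2|s^*|.\qquad∎$$

### 7.3 The pressure

The local weights can be negative, and $\tau$ has no valid tiling of the torus. So a lower bound on the pressure needs an argument.

**Lemma 7.4 (Pressure).** Along every run, $|p(t)-\max_up_k(u)|\le CV^{-k}$.

*Proof.* By (7.2), it suffices to show that $p(t)$ equals $f=\lim_kf_k=\lim_k\max_up_k(u)$.

1. *A deformation.* Start from the medium with parameter $\lambda$, and use the choices of the given run. After each step, reset the field to its value at $\lambda=1$. The hypotheses (6.1) then remain true for all $|\lambda|<2$.

Let $x^{(i)}$ be the $i$-fold decoding of $x$. The reset multiplies the weight of $x$ by
$$\exp\sum_{\text{cells of }x^{(i+1)}}\big(\mathrm{err}_i^{1}-\mathrm{err}_i^{\lambda}\big),$$
where the superscript is the value of $\lambda$. Let $Z^\lambda$ be the partition function with the first $k$ of these factors included. It is holomorphic in $\lambda$, and $Z^1=Z_N(t)$.

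For $0<\lambda\le1$ all its terms are positive. By Cauchy's estimate for the errors, $N^{-d}\log Z^\lambda$ is Lipschitz on $[1/2,1]$, uniformly in $k$ and $N$.

2. *Upper bound.* By Lemma 6.2(a), $Z^\lambda=e^{f_kN^d}\sum_yW_k^\lambda(y)$. There are at most $(1+|\tau|3^kV^k)^{\lceil N/B_k\rceil^d}$ configurations $y$. Each has weight of modulus at most $\exp(N^d(\kappa_kV^{-k}+\varepsilon_k))$. So for large $N$,
$$N^{-d}\log|Z^\lambda|\le f_k+\eta_k,\qquad\eta_k=C(k+1)V^{-k}+\varepsilon_k .\tag{7.3}$$
In particular $p(t)\le f$.

3. *Lower bound for small $\lambda$.* Take a valid pattern of side $\lfloor N/B_k\rfloor$ at level $k$, with a label of deficit zero. Encode it $k$ times, using all possible seeds. Each result is valid on all but $O(N^{d-1})$ sites of the torus; fill those arbitrarily. Away from them, decoding recovers the intermediate patterns.

By Lemma 6.2(d) we have $\mathrm{err}_i^0=0$. So at $\lambda=0$ the reset factors supply exactly the error terms of Lemma 6.2(b). Summing over the seeds, one level at a time, turns $h_i$ into $h_{i+1}+G_i$. Passing to a small $\lambda>0$ changes the reset factors and the $\Psi$-factors by at most $e^{C\lambda N^d}$. The $O(N^{d-1})$ mismatches do not affect the limit. Hence, enlarging the constant in $\eta_k$ if necessary,
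$$\liminf_NN^{-d}\log Z^\lambda\ge f_k-\eta_k-C\lambda\qquad(0<\lambda<1/2).\tag{7.4}$$

4. *Conclusion.* Suppose $p(t)<f-3\zeta$ with $\zeta>0$. The function
$$u(\lambda)=N^{-d}\log|Z^\lambda|-f_k-\eta_k$$
is subharmonic, and nonpositive by (7.3). By step 1 there is a segment $[\lambda_1,1]$, independent of $k$ and $N$, on which $u\le-\zeta$ for large $k$ and then large $N$.

The two-constants theorem [Ra, §4.3] gives $u(\lambda)\le-\zeta\chi(\lambda)$. Here $\chi$ is the harmonic measure of that segment in the slit disk; it is continuous and positive at $0$. For a small fixed $\lambda>0$ and large $k$, this contradicts (7.4). ∎

### 7.4 Slopes

Let $\rho_k=(k+1)/(10V^k)$. A dot denotes the derivative in $t$.

**Lemma 7.5 (Frozen choices).** Take a run of tolerance $c\le1$ at $t_0\in I$, and keep its choices while $t$ varies.

(a) The field $h_k$ is defined and holomorphic for $|t-t_0|\le\rho_k$. For real $t$ in this disk, the first $k$ choices begin a run of tolerance $c+1$.

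(b) For $|t-t_0|\le\rho_{k+1}$, the derivative of $\mathrm{err}_k$ has modulus at most $\varepsilon_k^{1/4}$. Moreover $|\dot s_k-2^k|\le2^k/100$, and with $\Delta_k=2^kV^{-k-1}$,
$$\big|\dot p_{k+1}(ub)-\dot p_k(u)-(8+8b)\Delta_k\big|\le0.2\,\Delta_k .\tag{7.5}$$

*Proof.* Suppose inductively that $|\dot h_k|\le V^k(1+\sum_{i<k}\varepsilon_i^{1/4})\le2V^k$ on the disk of radius $\rho_k$. Then $h_k$ moves by at most $(k+1)/5$ there. So step $k$ applies on the whole disk, by Lemma 7.3.

Since $\rho_{k+1}\le\rho_k/2$, Cauchy's estimate bounds the derivative of $\mathrm{err}_k$ on the next disk by $2\varepsilon_k^{1/2}/\rho_k\le\varepsilon_k^{1/4}$. Apart from the error and a constant, $h_{k+1}$ is a sum of $V$ values of $h_k$. This completes the induction and proves (a).

Now differentiate (6.2), starting from $\dot r_0=0$ and $\dot s_0=1$. We get $|\dot r_k|\le2\cdot10^{-4}$, then the bound on $\dot s_k$, and then (7.5). ∎

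Since $V\ge1000$, all steps after the $k$-th together change the slope by at most $0.05\,\Delta_k$. So the slopes of two labels that first differ in digit $i$ are at least $7\Delta_i$ apart.

*Proof of Proposition 7.1.* Suppose $p$ is differentiable on an open subinterval of $I$. Then $\dot p$ is continuous there, by convexity.

1. *Idealized phases.* Take a point $t_*$ of the subinterval and the run of tolerance $0$ at $t_*$. Let $j$ be large, so that $I_j=[t_*-\rho_j,\,t_*+\rho_j]$ lies in the subinterval. Freeze the first $j$ choices on $I_j$.

Let $k\ge j$ be least with $2^k\rho_j>3\theta_{k+1}$. Since $\theta_k$ grows like $(5/4)^k$, we have $k=O(j)$.

Consider the words $\nu$ of length $k+1$ that extend a label of level $j$. Define $\hat s_\nu(t)$ and $\hat p_\nu(t)$ by continuing from level $j$ along $\nu$, using (6.2) without errors. The estimates of Lemma 7.5(b) hold for these steps too. So on $I_j$ we have $\dot{\hat s}_\nu\ge2^k$, and the continuous functions $\dot{\hat p}_\nu$ are pairwise at least $7\Delta_k$ apart.

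2. *Every $t_0\in I_j$ has a word $\nu$ with*
$$|\dot p(t_0)-\dot{\hat p}_\nu(t_0)|\le\Delta_k,\qquad|\hat s_\nu(t_0)|\le3\theta_{k+1}.\tag{7.6}$$

Continue the frozen choices to a run of tolerance $1$ at $t_0$. Let $u_m$ be a label of deficit zero at level $m$. Along a subsequence, all the $u_m$ begin with the same word $\nu$ of length $k+1$.

Apply Lemma 7.4 at $t_0$ and, by Lemma 7.5(a), at $t_0\pm\rho_m$. This gives
$$p(t_0\pm\rho_m)-p(t_0)\ge p_m(u_m;t_0\pm\rho_m)-p_m(u_m;t_0)-CV^{-m}.$$
On this interval $\dot p_m(u_m)$ is within $0.05\Delta_k$ of $\dot p_{k+1}(\nu)$. Also $V^{-m}=o(\rho_m)$. Dividing by $\rho_m$ and using both signs, we get
$$|\dot p(t_0)-\dot p_{k+1}(\nu;t_0)|\le0.05\,\Delta_k.$$
The label $\nu$ survives, so (7.1) gives $|s_{k+1}(\nu)|\le1.2+2.5\theta_{k+1}$.

Dropping the errors from level $j$ onwards changes $s_{k+1}(\nu)$ and $\dot p_{k+1}(\nu)$ by at most $C2^k\varepsilon_j^{1/4}$. This is below $\Delta_k/2$ for large $j$, because $k=O(j)$ while $\varepsilon_j$ decreases doubly exponentially. This proves (7.6).

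3. *Conclusion.* The closed sets $\{t\in I_j:|\dot p-\dot{\hat p}_\nu|\le\Delta_k\}$ are disjoint, finite in number, and cover $I_j$. So a single word $\nu$ serves in (7.6) for all $t_0\in I_j$. But $\hat s_\nu$ increases across $I_j$ by at least $2^{k+1}\rho_j>6\theta_{k+1}$. This contradicts the second inequality of (7.6). ∎

## 8 Proof of the Amplifier Lemma

Drop the index $k$. Put $B'=nB$, $B^*=QB'$ and $\ell_0=10B'$. The letter $K$ denotes quantities bounded by $e^{C(k+1)}$. These include powers of $B$, the number $e^{C\kappa}$, and the pattern counts in Lemma 5.3.

The defects of the given medium will be called *old defects*. From now on a doomed cell is regarded as matching nothing, and "regular" and "defect" refer to this stricter rule.

### 8.1 Decoding

A cell of $x$ with a surviving label *votes* at the $101^d$ grid points of its patch, for the $\pi(\sigma)$-tile it shows there and for its own label. Define $x^\circ(z)$ to be a labeled tile that gets at least $\frac23101^d$ votes at $z$. If there is none, $z$ is vacant.

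The cells of $x^\circ$ do not overlap. Otherwise $x$ would have $\frac43101^d$ anchors in a cube of side $101B$.

Let $\mathrm{Dec}_1x$ be obtained from $x^\circ$ by replacing each complete colony with its tile of $(\sigma\otimes\Omega)\times U^{\mathrm s}$, and discarding the other cells. Addresses keep different colonies disjoint. Let $\mathrm{Enc}_1$ apply Lemma 4.2(b) and thicken, leaving vacancies where this is undefined. These two maps satisfy the hypotheses of Lemma 5.3 for every $\ell\ge\ell_0$.

Similarly, let $\mathrm{Dec}_2$ replace each complete colony of $\sigma\times U^{\mathrm s}$ by its tile, appending the digit to the label. Let $\mathrm{Enc}_2$ be the converse replacement. These maps satisfy the hypotheses for every $\ell\ge4B^*$.

The map $x\mapsto x^*$ applies $\mathrm{Dec}_1$, forgets the seeds, and applies $\mathrm{Dec}_2$.

**Lemma 8.1 (Repair).** Let $H=\mathrm{ball}(z,25B)$ and $\ell\ge\ell_0$.

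(a) If $x$ is regular on $\mathrm{ball}(z,\ell)\setminus H$, then some $\tilde x$ equals $x$ outside $H$ and is regular on $\mathrm{ball}(z,\ell)$.

(b) If $\tilde x$ is regular on $\mathrm{ball}(z,\ell)$ and $x=\tilde x$ outside $H$, then $x^\circ=\tilde x^\circ$.

*Proof.* (a) The cells around $H$ lie on one grid and have one label. The grid points in $H$ form a box with sides at most $51$. Removing it from a cube of side $101$ leaves a connected set. So all cells outside $H$ that vote at a given point near $H$ agree.

Any two adjacent grid points have a common voter outside $H$, so the agreed tiles form a valid pattern. Fill $H$ with the patches of this pattern.

(b) The set $H$ contains at most $51^d<\frac13101^d$ anchors. This is too few to create or to destroy a majority. ∎

### 8.2 Removing the doomed labels

Give a $\sigma$-cell with label $u$ and letter $a$ the field $h_1=(n^d-1)h(u,0)+h(u,a)$. This is the total field of its colony. Write $h(x,z)$ for the field of the cell of $x$ anchored at $z$, or $0$ if there is none. Then $h(x)-h_1(\mathrm{Dec}_1x)=\sum_z\varphi(z,x)$, where
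$$\varphi(z,x)=h(x,z)-h(x^\circ,z)+h(x^\circ,z)\,\mathbf 1[z\text{ is in no complete colony of }x^\circ].$$
This function depends only on $x$ in $\mathrm{ball}(z,\ell_0)$, and vanishes if $x$ is regular there.

Let $\mathrm{New}(x)$ be the set of anchors of doomed cells that have address $(1,\dots,1)$ and no old defect within distance $\ell_0$. Put
$$F^1_{S'}(x)=e^{\sum_z\varphi(z,x)}\sum_{S:\ S\cup\mathrm{New}(x)=S'}F_S(x).$$
Then $W(x)=e^{h_1(\mathrm{Dec}_1x)}\,\Sigma F^1(x)$.

**Lemma 8.2.** The family $F^1$ has range $\ell=5\ell_0$ and activity $K\varepsilon^{3/4}$.

*Proof.* A doomed cell is within $2\ell_0$ of an old defect or within $B'$ of $\mathrm{New}(x)$. So in a nonzero term all defects lie in $S'^{\,3\ell_0}$, and $\varphi$ is supported in $S'^{\,4\ell_0}$. Thus (5.1) holds with
$$w^1(T',x)=\exp\Big(\sum_{z\in T'^{\,4\ell_0}}\varphi(z,x)\Big)\sum_Tw(T,x).\tag{8.1}$$
The sum is over the sets $T$ such that $T\cup(\mathrm{New}(x)\cap T'^{\,\ell})=T'$ and all old defects in $T'^{\,\ell}$ lie in $T^{25B}$.

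Fix such a $T$. We bound the real part of the exponent.

- The terms $h(x,z)$ and the last term of $\varphi$ are at most $\kappa$ per cell. Together they give at most $C\kappa|T'|$.
- Suppose there is no old defect within $50B$ of $z$. Then $h(x,z)-h(x^\circ,z)$ is zero, unless $z$ anchors a doomed cell; in that case its real part is at most $-\theta$. Each point of $\mathrm{New}(x)$ has its own colony of $n^d$ such cells, which contributes a factor of at most $e^{-n^d\theta}=\varepsilon$.
- All other points are within $75B$ of $T$. They hold at most $151^d|T|$ cells of $x^\circ$, each with $-\mathrm{Re}\,h\le8\theta$. Since $n^d\ge32\cdot151^d$, they contribute a factor of at most $\varepsilon^{-|T|/4}$.

There are at most $2^{|T'|}$ sets $T$. Hence $|w^1(T',x)|\le(K\varepsilon^{3/4})^{|T'|}$. ∎

Suppose that $T'$ is a fixed nonempty finite set and $T=\emptyset$. Then $T'\subset\mathrm{New}(x)$, and there are no old defects in $T'^{\,\ell}$. Near a point of $T'$ with largest first coordinate, $\mathrm{New}(x)$ would have further points beyond it, which is impossible. So every term of (8.1) contains a nonempty set of old marks.

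### 8.3 What an isolated mark can see

Transport $F^1$ by $\mathrm{Dec}_1$. The result $F^2$ has range $3\ell$ and activity $K\varepsilon^{3/4}$. Let $H=\mathrm{ball}(z,25B)$.

**Lemma 8.3 (Isolated marks).** The local weight of $\{z\}$ in $F^2$ may be taken to be
$$\mathbf 1[y\text{ is regular on }\mathrm{ball}(z,3\ell)]\cdot\Gamma,$$
where $|\Gamma|\le K\varepsilon^{3/4}$ and $\Gamma$ is a function of $\mathrm{Enc}_1y$ on $\mathrm{ball}(z,50B)$.

*Proof.*

1. Suppose $w^1(\{z\},x)\ne0$. Then $\mathrm{ball}(z,\ell)\setminus H$ has no old defects, so it carries a single label. This label survives, for otherwise $\mathrm{New}(x)$ would have points there. So $\mathrm{New}(x)$ misses the ball, and the only term of (8.1) is $T=\{z\}$. By Lemma 8.1,
$$w^1(\{z\},x)=\mathbf 1[x\text{ is regular on }\mathrm{ball}(z,\ell)\setminus H]\;w(\{z\},x)\,e^{h(x|_H)-h(\tilde x|_H)}.\tag{8.2}$$

2. In a nonzero term of (5.2), $\tilde x$ is regular on $\mathrm{ball}(z,3\ell)$ and has the same decoding as $x$. Therefore $y$ is regular on that ball, and $\tilde x=\mathrm{Enc}_1y$. In particular $x=\mathrm{Enc}_1y$ outside $H$.

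3. Conversely, let $y$ be regular on $\mathrm{ball}(z,3\ell)$. The only case that matters is when it is regular on $\mathrm{ball}(z,9\ell)$. By Lemma 8.1(b), every configuration that equals $\mathrm{Enc}_1y$ outside $H$ then satisfies the conditions of the sum in (5.2).

So $\Gamma$ is the sum of (8.2) over all ways of refilling $H$ in $\mathrm{Enc}_1y$. This involves only $\mathrm{ball}(z,50B)$. It is bounded as in Lemma 8.2. ∎

Now sum over the seeds. Each $\sigma$-cell gains the field $\log|\Omega|$, and $F^2$ is replaced by its average over independent uniform seeds. Different components depend on disjoint sets of seeds, so the average is a local system with the same range and activity.

Let $\alpha(z,y)$ be its local weight for $\{z\}$. The pattern that $\Gamma$ reads is determined by a cube of $\pi(\sigma)$-tiles of side $201$. Apply Lemma 4.2(c). For $y$ regular on $\mathrm{ball}(z,3\ell)$, the number $\alpha(z,y)$ depends only on

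- the label,
- the position of $z$ in its cell, and
- the letters of the cells within $3B'$ of $z$.

For other $y$ it vanishes. By Lemma 5.4, the weight of a configuration $y$ of $\sigma\times U^{\mathrm s}$ is now
$$\exp\Big(\sum_{\text{cells of }y}(h_1+\log|\Omega|)+\sum_z\log(1+\alpha(z,y))\Big)\,\Sigma F^3(y).\tag{8.3}$$
The system $F^3$ has activity $K\varepsilon^{3/2}$ and range $15\ell=750B'\le4B^*$.

### 8.4 The new medium

Consider a colony of $\sigma$, with label $u$, digit $b$ and simulated letter $a$, such that $y$ is regular within $2B^*$ of its anchor. Define
$$\mathrm{err}(ub,a)=\sum_{z\text{ in its body}}\log(1+\alpha(z,y)).$$
By Lemma 4.3(b), the letters seen from these points $z$ are determined by $(b,a)$, since neighboring colonies show only zeros near their boundary. So the sum depends only on $(u,b,a)$. If no such colony can occur, set the error to $0$. In either case $|\mathrm{err}|\le K\varepsilon^{3/4}\le\varepsilon^{1/2}$.

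Define $h^*$ by the formula of Lemma 6.2(b). The exponent in (8.3) equals
$$GN^d/(B^*)^d+h^*(\mathrm{Dec}_2y)+\sum_z\varphi_2(z,y),$$
with $\varphi_2$ as follows.

- At the anchor of a complete colony, $\varphi_2$ is the sum of $\log(1+\alpha)$ over its body, minus $\mathrm{err}$. At the other points of the body it is $0$.
- Outside the bodies of complete colonies, $\varphi_2=\log(1+\alpha(z,y))-G/(B^*)^d$. If a cell is anchored at $z$, we add $h_1+\log|\Omega|$.

The function $\varphi_2$ depends only on $y$ in $\mathrm{ball}(z,4B^*)$, and vanishes when $y$ is regular there. By (6.1), its positive real part sums to at most $C\kappa$ over a ball of radius $8B^*$.

Absorb $\varphi_2$ by Lemma 5.5, and transport by $\mathrm{Dec}_2$. The resulting system has range $24B^*\le25B^*$ and activity $K\varepsilon^{3/2}\le\varepsilon^{5/4}$. This proves (a) and (b).

All operations were finite sums and products, exponentials, and the functions $\log(1+\alpha)$ and $1/(1+\alpha)$ with $|\alpha|<1/2$. This proves (c).

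For (d), we saw after Lemma 8.2 that the local weight of a fixed nonempty set in $F^1$ always contains an old local weight as a factor. Under the hypothesis of (d) these vanish. Then $\alpha=0$, so $\mathrm{err}=0$, and the remaining operations keep the local weights zero. ∎

## 9 Some open problems

**Few spin values.** Can transitions be dense in an open set of finite-range *pair* interactions on two spin values? The construction gives no useful bound on the number of spin values needed.

**More phases.** We obtain at least two coexisting phases on a dense set. In Israel's large space, interactions with infinitely many phases are dense. Can interactions with at least $m$ phases be dense in an open subset of $\mathcal B_\delta$, for every $m$?

**A positive statement.** The phase rule holds under the hypotheses of Pirogov–Sinai theory. Is there a natural condition, valid at all temperatures, that excludes hierarchical computation and makes the transitions nowhere dense?

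## References

[BHM] S. Bravyi, M. Hastings, S. Michalakis, Topological quantum order: stability under local perturbations, *J. Math. Phys.* 51 (2010), 093512.

[DEE] B. Derrida, J.-P. Eckmann, A. Erzan, Renormalisation groups with periodic and aperiodic orbits, *J. Phys. A* 16 (1983), 893–906.

[DRS] B. Durand, A. Romashchenko, A. Shen, Fixed-point tile sets and their applications, *J. Comput. System Sci.* 78 (2012), 731–764; arXiv:0910.2415.

[DvE] H. A. M. Daniëls, A. C. D. van Enter, Differentiability properties of the pressure in lattice systems, *Commun. Math. Phys.* 71 (1980), 65–76.

[FS] M. E. Fisher, W. Selke, Infinitely many commensurate phases in a simple Ising model, *Phys. Rev. Lett.* 44 (1980), 1502–1505.

[G] P. Gács, Reliable cellular automata with self-organization, *J. Stat. Phys.* 103 (2001), 45–267.

[GKK] K. Gawędzki, R. Kotecký, A. Kupiainen, Coarse-graining approach to first-order phase transitions, *J. Stat. Phys.* 47 (1987), 701–724.

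[GM] G. Gallavotti, S. Miracle-Solé, Statistical mechanics of lattice systems, *Commun. Math. Phys.* 5 (1967), 317–323.

[I1] R. B. Israel, Existence of phase transitions for long-range interactions, *Commun. Math. Phys.* 43 (1975), 59–68.

[I2] R. B. Israel, *Convexity in the Theory of Lattice Gases*, Princeton University Press, 1979.

[ISW] Y. Ishai, A. Sahai, D. Wagner, Private circuits: securing hardware against probing attacks, *CRYPTO 2003*, 463–481.

[KQ] T. Kucherenko, A. Quas, Flexibility of the pressure function, *Commun. Math. Phys.* 395 (2022), 1431–1461.

[MBK] S. R. McKay, A. N. Berker, S. Kirkpatrick, Spin-glass behavior in frustrated Ising models with chaotic renormalization-group trajectories, *Phys. Rev. Lett.* 48 (1982), 767–770.

[MT] J. Miękisz, S. Taati, Quasicrystalline Gibbs states in 4-dimensional lattice-gas models with finite-range interactions, arXiv:2512.24436.

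[PS] S. A. Pirogov, Ya. G. Sinai, Phase diagrams of classical lattice systems, *Theor. Math. Phys.* 25 (1975), 1185–1192.

[Ra] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[Ru] D. Ruelle, A heuristic theory of phase transitions, *Commun. Math. Phys.* 53 (1977), 195–208.

[So] A. D. Sokal, More surprises in the general theory of lattice systems, *Commun. Math. Phys.* 86 (1982), 327–336.

[vEFS] A. C. D. van Enter, R. Fernández, A. D. Sokal, Regularity properties and pathologies of position-space renormalization-group transformations, *J. Stat. Phys.* 72 (1993), 879–1167.

[Z] M. Zahradník, An alternate version of Pirogov–Sinai theory, *Commun. Math. Phys.* 93 (1984), 559–581.
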